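\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inte}{int}

\title{Optimal $\Z_2$--Systolic Freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Among metrics of bounded geometry and volume at most $V$ on $S^p\times S^q$, $p+q\ge3$, the largest product of the $\Z_2$--systoles of dimensions $p$ and $q$ has order $V\log V$ if $p$ or $q$ is $1$, and order $V^2$ otherwise. The first rate is attained on every closed orientable manifold of dimension at least three with $H_1\ne0$. The second is attained on every closed $4$--manifold with $H_2\neq0$. In particular, $\CP^2$ is systolically free modulo two.
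\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

The area of a closed surface other than the sphere bounds the square of the length of its shortest essential loop. In dimension $n=p+q$ the analogous statement would be
\begin{equation}\label{rigid}
\sys_p(M)\cdot\sys_q(M)\le C\,\vol(M).
\end{equation}
Gromov \cite{G} showed that this fails for integral cycles. Its failure is called \emph{systolic freedom}.

Here are our conventions. Homology has $\Z_2$ coefficients unless another ring is named. The manifold $M$ is smooth, closed and connected, and $\sys_k(M)$ is the infimum of the $k$--areas of smooth singular cycles that are nonzero in $H_k(M)$. A metric has \emph{bounded geometry} if its sectional curvatures lie in $[-1,1]$ and its injectivity radius is at least $1$. We write $V$ for its volume. The positive constants $c$ and $C$ depend only on $M$ and on choices made once and for all.

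Freedman \cite{Fr} disproved \eqref{rigid} over $\Z_2$, on $S^2\times S^1$. He asked how fast the ratio of the two sides can grow once the curvature is normalized, and observed that in his example it grows much more slowly than $(\log V)^{1/2}$. If the topology may vary, the rate $(\log V)^{1/2}$ is attained \cite{FML}, and $\log V$ is attained by $2$--complexes that are not manifolds \cite{EKZ}. In the other direction, Alpert, Balitskiy and Guth \cite{ABG} proved $\sys_1\cdot\sys_{n-1}\le C_\epsilon V^{1+\epsilon}$, and suggested that a polylogarithmic bound might hold.

More freedom is possible when $p,q\ge2$. Freedman and Hastings \cite{FH} turned quantum codes into $11$--manifolds with $\sys_4\cdot\sys_7\ge V^2/(\log V)^C$, and did the same in higher dimensions. Fr\k{a}czyk and Lowe \cite{FL} obtained a power law for $(p,q)=(2,14)$ from locally symmetric spaces. In both constructions the manifold changes along the sequence. On a fixed manifold even the qualitative question has been unsettled: the freedom of $\CP^2$ is posed as a problem in \cite{Fr}, and that of both $\CP^2$ and $\RP^3$ in \cite{KS}. We know of no later solution, though $\RP^3\#\RP^3$ is treated in \cite{Ch}.

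We prove the following (Theorem \ref{main}). If $M$ is orientable, $n\ge3$ and $H_1(M)\ne0$, then $M$ has metrics of bounded geometry and arbitrarily large volume with
\begin{equation}\label{resA}
\sys_{n-1}\ge cV,\qquad \sys_1\ge c\log V.
\end{equation}
If $M$ is any $4$--manifold with $H_2(M)\ne0$ and $p=q=2$, or if $M=S^p\times S^q$ with $p,q\ge2$, it has such metrics with
\begin{equation}\label{resB}
\sys_p\ge cV,\qquad \sys_q\ge cV.
\end{equation}
In both cases the product of the two systoles is optimal up to the constant (Proposition \ref{upper}). Thus \eqref{resA} is the sharp form of Freedman's theorem, on his manifold $S^2\times S^1$. And \eqref{resB} gives the greatest possible freedom already in dimension four, the lowest in which \cite{ABG} allows a power law. It also answers Freedman's question about $\CP^2$ (Theorem \ref{free}).

The method is to build, on part of $M$, one codimension one foliation to which no homologically nontrivial cycle can be nearly tangent. We then stretch the metric across the leaves.

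Several ingredients are borrowed. The use of expansion to control unoriented cycles, and of Dehn surgery to restore the topology, comes from \cite{Fr}. The holonomy of our foliation is a monotone expander in the sense of Bourgain and Yehudayoff \cite{BY}, in the form given by Boutonnet, Ioana and Salehi Golsefidy \cite{BISG}. That result is the one deep theorem we quote. The homology of the leaves imitates an expander code \cite{SS}. The idea of twisting such a code along a circle, and of comparing a word with its translates, is taken from the quantum codes of Hastings, Haah and O'Donnell \cite{HHO} and especially of Panteleev and Kalachev \cite{PK1}. Continuity of translation plays a similar role in Ioana's rigidity theorems \cite{I}. In our setting the translations do not commute with the holonomy, and Lemma \ref{rigidity} is what makes up for this.

\section{The Examples}

Let $\T=\R/\Z$ be the circle of rays in $\R^2$, with Lebesgue measure $|\cdot|$. The group $SL_2(\R)$ acts on $\T$. Let $\Gamma$ be the subgroup of $SL_2(\Z[\frac12])$ consisting of the matrices congruent to the identity modulo $3$.

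The input to the construction is a list $\gamma_1,\dots,\gamma_{2r}\in\Gamma$, in which each element occurs as often as its inverse, and a list of vectors $v_1,\dots,v_{2r}\in\{0,1\}^r$. Put
$$
\nu=\frac1{4r}\sum_k\delta_{\gamma_k}+\frac1{8r^2}\sum_{j,k}\delta_{\gamma_j\gamma_k},
\qquad
\mathcal Pf(\theta)=\sum_\gamma\nu(\gamma)f(\gamma\theta).
$$
We require three properties.
\begin{enumerate}
\item[(i)] Every element of the support of $\nu$ acts on $\T$ with derivative in $[\frac12,2]$.
\item[(ii)] There is $\delta_0>0$ such that $\|\mathcal P1_S\|_2\le\frac1{2400}|S|^{1/2}$ for every measurable $S\subset\T$ with $|S|\le\delta_0$.
\item[(iii)] Over each of the fields $\Z_2$ and $\Q$, every nonzero vector has nonzero dot product with at least $r/5$ of the $v_k$. Any $r/5$ or fewer of the $v_k$ are linearly independent, even after their first coordinates are deleted.
\end{enumerate}
These lists are produced at the end of the section. Rational coefficients are needed only for the last assertion of Theorem \ref{free}.

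\paragraph{Test families.}
Suppose an open set $U$ in a manifold carries a smooth codimension one foliation, not necessarily co-oriented. A \emph{test family} is a smooth family of singular simplices $\sigma_t$ in $U$, with $t$ in a compact interval, such that each $\sigma_t$ lies in a leaf and $\partial\sigma_t/\partial t$ is nowhere tangent to the leaves. A \emph{test system} is a finite set of test families. A smooth family of chains is regarded as the families of its simplices.

The \emph{defect} of an open set $O$ is the measure of $\{t:\sigma_t\not\subset O\}$, summed over the system. A system in $M$ \emph{carries} $H_j(M)$ if its simplices have dimension at most $j$, and $H_j(O)\to H_j(M)$ is onto for every open $O\subset M$ of sufficiently small defect.

\paragraph{A flat circle bundle in $S^4$.}
We first realize a matrix by equivariant linking numbers, in the manner of Levine \cite{Le}. Take a trivial link in $S^3$ with components $a_1,\dots,a_r,e_1,\dots,e_{2r}$. The group of its complement is free on the meridians $x_j$ of the $a_j$ and $u_k$ of the $e_k$. Let $b_i$ be a small meridian circle of $a_i$.

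Pushing a finger of $b_i$ along an arc and through $e_k$ multiplies its homotopy class by a conjugate of $u_k^{\pm1}$, which we may prescribe by choosing the arc. By such moves, arrange that $b_i$ represents
\begin{equation}\label{word}
x_i\prod_k\ \prod_{j:\,(v_kv_k^T)_{ij}=1}(x_ju_kx_j^{-1})\,u_k^{-1}.
\end{equation}
If we forget the $e_k$, these moves are isotopies. So the $a_i$ and $b_i$ still form a split union of Hopf links, and $0$--framed surgery on all of them returns $S^3$. Let $K$ be the exterior of the $e_k$ in this new $3$--sphere.

Let $F$ be the free group on the $u_k$, and let $\widetilde S$ be the universal cover of the exterior of the $e_k$ before surgery. The $a_i$ and $b_i$ lift to closed curves in $\widetilde S$. Performing the surgeries upstairs gives a regular cover $\widetilde K\to K$ with group $F$. Let $F$ act on $\T$ by $u_k\mapsto\gamma_k$, and set
$$W=(\widetilde K\times\T)/F.$$
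This is foliated by the images of the maps $\iota_\theta(p)=[p,\theta]$, which satisfy
\begin{equation}\label{equiv}
\iota_\theta(up)=\iota_{u^{-1}\theta}(p),\qquad u\in F.
\end{equation}
The oriented circle bundle $W\to K$ is pulled back from a graph, so it is trivial. We may therefore embed $W\cong K\times S^1\subset D^3\times S^1\subset S^4$.

Let $X\subset\widetilde S$ be the exterior of all lifts of the $a_i$ and $b_i$. Choose the lifts $\tilde a_i,\tilde b_i$ determined by the base point. Write $x_i,y_i$ for their meridians and $\hat a_i,\hat b_i$ for their surgery longitudes. Since $\widetilde S$ is simply connected, linking numbers in it are defined and symmetric. A loop in $X$ is homologous in $X$ to the sum of the meridians of all the lifted curves, weighted by its linking numbers with them.

The $a_j$ bound disjoint discs missing the $e_k$, so $\hat a_j$ links no lift of any $a_i$. Reading off the crossings of these discs from \eqref{word}, we see that the linking number of $\tilde b_i$ with $u\tilde a_j$ is the coefficient of $u$ in the $(i,j)$ entry of
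$$A=\mathrm{id}+\sum_k(1-u_k)\,v_kv_k^T.$$
Let $\bar A$ be obtained by replacing each $u_k$ by $u_k^{-1}$. As $A$ is a symmetric matrix, we get, in vector notation,
\begin{equation}\label{relations}
\hat a=\bar Ay,\qquad \hat b=Ax+A'y\qquad\text{in }H_1(X;\Z).
\end{equation}
Here $A'$ is some matrix over $\Z[F]$, whose value will not matter. Each $\hat a_i$ and $\hat b_i$ bounds a meridian disc in its surgery solid torus.

\paragraph{The plug.}
Let $N$ be the surgery solid torus of $b_1$. Give it coordinates $\varphi\in\R/\Z$ and $w\in\mathbb C$, $|w|\le3$, so that $\hat b_1=\{\varphi=0,\,|w|=3\}$ and $y_1=\{w=3\}$. The chosen lift of $N$ identifies the part of $W$ over $N$ with $N\times\T$, foliated by the levels of $\theta$. We now change the foliation there.

Put $I=(\frac14,\frac12)$ and $h(t)=\frac38-\frac t2$. In the $(|w|,\theta)$--plane draw nested smooth arcs $\beta_t$, $t\in I$, that foliate a band. The arc $\beta_t$ enters along $\theta=h(t)$, turns, descends along $|w|=t$, turns again, and leaves along $\theta=-h(t)$. It is horizontal for $|w|\ge2$ and vertical for $|\theta|\le\frac1{10}$.

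Keep the old foliation on the interior of $W$ outside $\{|w|\le2\}\subset N\times\T$, and keep it also on $N\times(\frac38,\frac58)$. Add the hypersurfaces $\{(|w|,\theta)\in\beta_t\}$. The result is a foliation of an open subset of $S^4$.

With $z=20(\varphi+i\theta)$, let $B$ be the bidisc $\{|z|\le1,\,|w|\le1\}$. Near $B$ the leaves are the hypersurfaces $|w|=t$, $t\in I$. The \emph{plug} is the $4$--ball
$$G=S^4\setminus\inte B.$$
Its boundary contains the curves $m_t=\{z=i,\,|w|=t\}$ and $l_t=\{|z|=1,\,w=t\}$.

Fix compact intervals $I_0\subset I$ and $J_0\subset(\frac38,\frac58)$ of positive length. The test system of the plug consists of the following families.
\begin{itemize}
\item[(A)] For $\theta\in\T$, the images under $\iota_\theta$ of the loops $x_i,y_i,\hat b_1$, of fixed $2$--chains in $X$ realizing \eqref{relations}, and of the meridian discs bounded by all $\hat a_i$ and by $\hat b_2,\dots,\hat b_r$.
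\item[(B)] For $\theta\in J_0$, the disc $\{\varphi=0\}\times\{\theta\}\subset N\times\T$, with boundary $\iota_\theta\hat b_1$.
\item[(C)] For $t\in I_0$, two surfaces lying over $\beta_t$. The first is the annulus $\{\varphi=0,\,\theta\ge\frac1{20}\}$, which joins $m_t$ to $\iota_{h(t)}\hat b_1$. The second is the punctured annulus $\{\arg w=0\}\setminus\inte B$, which shows that $l_t$ is homologous to $\pm(\iota_{h(t)}y_1-\iota_{-h(t)}y_1)$.
\end{itemize}

Suppose a $4$--manifold contains a bidisc near which it is foliated by $|w|=t$, $t\in I$. To \emph{insert a plug} is to replace that bidisc by $G$, using collars along which $|w|$ is constant in the foliated region. The foliations fit together. The operation is a connected sum with $S^4$, so the result is diffeomorphic to the original manifold, by a map that is the identity away from the bidisc.

\paragraph{Example 1: four-manifolds.}
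Choose connected embedded surfaces $\Sigma_a$, in general position, that generate $H_2(M)$. Let $P$ be a smooth regular neighborhood of their union, and foliate a collar $\partial P\times I$ by parallel copies of $\partial P$. On each $\Sigma_a$, away from the crossings, choose a bidisc $B_a$ in which $\Sigma_a=\{w=0\}$ and the leaf $\partial P\times\{t\}$ is $\{|w|=t\}$. Put $Q=\partial P\setminus\bigcup\inte B_a$. We claim that
\begin{equation}\label{onto}
H_2(Q,\partial Q)\longrightarrow H_2\Big(M,\bigcup B_a\Big)\cong H_2(M)\quad\text{is onto.}
\end{equation}

To see this, let $P^\circ$ be the closure of $P\setminus\bigcup B_a$, and let $D$ be the union of the solid tori $P\cap\partial B_a$. Then $\partial P^\circ=Q\cup D$. The punctured surfaces define classes in $H_2(P^\circ,D)$ that map to generators of $H_2(M)$. Their union is a deformation retract of $P^\circ$ and has the homotopy type of a graph. Hence $H_2(P^\circ,\partial P^\circ)\cong H^2(P^\circ)=0$. By excision and the sequence of the triple, $H_2(Q,\partial Q)=H_2(\partial P^\circ,D)$ maps onto $H_2(P^\circ,D)$. This proves \eqref{onto}.

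Choose chains $T_a$ in $Q$ that represent the generators. Since $\partial Q$ consists of tori, we may arrange that the parallel copy $T_{a,t}$ has as boundary a combination of the curves $m_t,l_t$ on the various $\partial B_b$. Now insert a plug $G_a$ at each $B_a$. The test system consists of the $T_{a,t}$, $t\in I_0$, and the systems of the plugs.

\paragraph{Example 2: $S^p\times S^q$ with $p,q\ge2$.}
Take tubular neighborhoods $X_p=S^{p-2}\times D^2\subset S^p$ and $X_q=S^{q-2}\times D^2\subset S^q$, with discs of radius $10$. Then $X_p\times X_q=S^{p-2}\times S^{q-2}\times\mathcal B$, where the box $\mathcal B=D^2\times D^2$ has coordinates $(z,w)$.

In $\mathcal B$ make the construction of Example 1 with the two discs $D^2\times0$ and $0\times D^2$. The leaves are the hypersurfaces $\min(|z|,|w|)=t$, $t\in I$, with their corners rounded, and one plug is inserted on each disc. Multiply the leaves by $S^{p-2}\times S^{q-2}$. Extend them over $(S^p\setminus X_p)\times X_q$ by $|w|=t$, and over $X_p\times(S^q\setminus X_q)$ by $|z|=t$.

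The disc $D^2\times\{t\}$, punctured at the first plug and at the crossing, lies in a leaf. The boundary of the puncture at the crossing is a meridian of $0\times D^2$, which an annulus in the leaf joins to $m_t$ on the second plug. Together these form a chain $T_t$ in the leaf. Its boundary is $\partial D^2\times\{t\}$, plus $l_t$ on the first plug, plus $m_t$ on the second.

Fix $x'\in S^{q-2}$. The $p$--dimensional test system consists of the products of $S^{p-2}\times\{x'\}$ with $T_t$ and with the test families of both plugs, together with
$$(S^p\setminus\inte X_p)\times\{(x',t)\},\qquad t\in I_0.$$
The $q$--dimensional system is defined symmetrically. If $p=q$ we take their union.

\paragraph{Example 3: orientable manifolds with $n\ge3$.}
Represent a basis of $H_1(M)$ by disjoint loops, with tubular neighborhoods $D^{n-1}\times\RP^1$. In $D^{n-1}$ let $K'$ be an open regular neighborhood of a wedge of $2r$ circles. The flat $SL_2(\R)$--bundle over $K'$ with holonomies $\gamma_k$ is trivial as a bundle. A trivialization gives a foliation of $K'\times\RP^1$, transverse to the fibres, and a compatible foliation of the double cover $K'\times\T$. A loop in $K'\times\RP^1$ is homologous to the core if it does not lift to a closed loop in this cover. Otherwise it is null-homologous in $M$.

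Do this in each tubular neighborhood. The test families are the leafwise lifts of the $2r$ circles, parametrized by their initial points in $\RP^1$.

\paragraph{The input.}
It remains to establish (i)--(iii). The group $\Gamma$ contains dense subgroups of the upper and lower unipotent groups, so it is dense in $SL_2(\R)$. Let $\pi$ be the unitary representation on $L^2(\T)$ given by $\pi(\gamma^{-1})f=\sqrt{\gamma'}\,f\circ\gamma$. We use \cite[Corollary C]{BISG}, for the homogeneous space $\T$:
\begin{quote}
\emph{Let $\Gamma<SL_2(\R)$ be a dense subgroup whose matrices have algebraic entries. Every neighborhood of the identity contains a finite set $T\subset\Gamma$ such that, for $\mu_0=\frac1{2|T|}\sum_{\gamma\in T}(\delta_\gamma+\delta_{\gamma^{-1}})$, we have $\|\pi(\mu_0)f\|_2\le\frac12\|f\|_2$ for all $f$ orthogonal to some finite dimensional subspace of $L^2(\T)$.}
\end{quote}
Choose the neighborhood so small that all products of at most $28$ elements of $T\cup T^{-1}$ have derivative in $[\frac12,2]$. The measure $\mu=\mu_0^{*14}$ is the uniform measure on a symmetric list, and $\nu=\frac12(\mu+\mu*\mu)$. This gives (i).

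The operator $\pi(\nu)$ is the sum of an operator of norm at most $2^{-14}$ and an operator of finite rank. The latter sends $1_S$ to a function of norm $o(|S|^{1/2})$ as $|S|\to0$, by the Cauchy--Schwarz inequality. Since $0\le\mathcal P1_S\le\sqrt2\,\pi(\nu)1_S$, we obtain (ii).

Repeating the list does not change $\nu$, so we may assume that its length $2r$ is large. Choose the $v_k$ independently and uniformly. The index set has at most $2^{0.94r}$ subsets of size at most $r/5$. So the two parts of (iii) fail over $\Z_2$ with probabilities at most $2^r2^{0.94r}2^{-2r}$ and $2^{0.94r}2^{1-r}$, and some choice satisfies both. Each part says that certain submatrices have full rank, so it then holds over $\Q$ too.

\section{Verification of Freedom}

We first show that certain equations on the circle have no approximate solutions other than approximate constants.

\begin{lem}\label{rigidity}
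Let $f$ be a measurable function from $\T$ to a countable set, and let $E\subset\T$ satisfy $|E|<\delta_0/32$. Suppose that whenever $\theta,\theta'\notin E$ and $f(\theta)\ne f(\theta')$,
\begin{equation}\label{split}
\nu\{\gamma:f(\gamma\theta)\ne f(\gamma\theta')\}\ge\tfrac1{200}.
\end{equation}
Then $f$ is constant off a set of measure at most $4|E|$.
\end{lem}

\begin{proof}
The measure of $\{\theta:f(\theta+\xi)\ne f(\theta)\}$ is a subadditive function of $\xi$. It tends to $0$ with $\xi$, so it is continuous. Let $d(s)$ be its maximum over $|\xi|\le s$. Then $d$ is continuous, $d(0)=0$, and $d(2s)\le2d(s)$.

Fix $s>0$ with $d(s)\le\delta_0/8$. Let $S$ be the set of $\theta$ such that $f(\theta+\xi)\ne f(\theta)$ for a set of $\xi\in[-2s,2s]$ of measure at least $s$. Markov's inequality gives
$$|S|\le4d(2s)\le8d(s)\le\delta_0.$$
If two points outside $S$ are at distance at most $2s$, then $f$ takes the same value at both. Indeed, the intervals of radius $2s$ around them overlap in length at least $2s$, so some point of the overlap agrees with each.

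Now suppose that $|\xi|\le s$, that $\theta,\theta+\xi\notin E$, and that $f(\theta)\ne f(\theta+\xi)$. By (i), for each $\gamma$ counted in \eqref{split}, one of $\gamma\theta$ and $\gamma(\theta+\xi)$ lies in $S$. So one of $\theta$ and $\theta+\xi$ lies in $S^*=\{\mathcal P1_S\ge\frac1{400}\}$. By (ii), $|S^*|\le|S|/36$. Therefore
$$d(s)\le2|E|+2|S^*|\le2|E|+\tfrac49d(s),$$
and so $d(s)\le4|E|$.

Thus $d$ takes no value in the interval $(4|E|,\delta_0/8]$. By continuity, $d(s)\le4|E|$ for all $s$. The set of pairs $(\theta,\theta')$ with $f(\theta)\ne f(\theta')$ consequently has measure at most $4|E|$, and Fubini's theorem finishes the proof.
\end{proof}

\begin{lem}\label{code}
Let $H$ be a countable vector space over $\Z_2$ or $\Q$, let $f\colon\T\to H^r$ be measurable, and let $A_0$ be an integer $r\times r$ matrix. Put $\kappa_k=\gamma_k$ for all $k$, or $\kappa_k=\gamma_k^{-1}$ for all $k$. Suppose that the last $r-1$ coordinates of
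\begin{equation}\label{operator}
A_0f(\theta)-\sum_kv_k\,\big(v_k\cdot f(\kappa_k\theta)\big)
\end{equation}
are constant off a set $E_0$ of measure $\delta$. If $\delta$ is small enough, then $f$ is constant off a set of measure at most $C\delta$. Neither the threshold nor $C$ depends on $H$ or $f$.
\end{lem}

\begin{proof}
Property (iii) extends to vectors and coefficients in $H$, by applying linear functionals. Put $E=\bigcup_k\kappa_kE_0$, and let $\theta,\theta'\notin E$ have $f(\theta)\ne f(\theta')$. There are at least $r/5$ indices $k$ with $v_k\cdot(f(\theta)-f(\theta'))\ne0$.

For such a $k$, consider $\tau=\kappa_k^{-1}\theta$ and $\tau'=\kappa_k^{-1}\theta'$, which lie outside $E_0$. If $f(\tau)\ne f(\tau')$, the element $\kappa_k^{-1}$ contributes $1/(4r)$ to \eqref{split}. Otherwise, subtract the values of \eqref{operator} at $\tau$ and $\tau'$. In the last $r-1$ coordinates we obtain
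$$\sum_jv_j\zeta_j=0,\qquad \zeta_j=v_j\cdot\big(f(\kappa_j\tau)-f(\kappa_j\tau')\big),\qquad\zeta_k\ne0.$$
By (iii), more than $r/5$ of the $\zeta_j$ are nonzero. The corresponding elements $\kappa_j\kappa_k^{-1}$ contribute at least $1/(40r)$ to \eqref{split}.

Because the list is symmetric, these contributions come from distinct terms in the definition of $\nu$. Their total is at least $\frac r5\cdot\frac1{40r}=\frac1{200}$, and Lemma \ref{rigidity} applies.
\end{proof}

\begin{prop}\label{plug}
Let $O$ be a relatively open subset of the plug $G$, with sufficiently small defect $\delta$. Then $m_t$ and $l_t$ lie in $O$ and are null-homologous there, over $\Z_2$ and over $\Q$, for all $t\in I_0$ outside a set of measure $C\delta$.
\end{prop}

\begin{proof}
Let $H$ be the first homology of $O$ over either field. Define $\mathbf x,\mathbf y\colon\T\to H^r$ and $\mathbf b\colon\T\to H$ by taking the classes of $\iota_\theta x_i$, $\iota_\theta y_i$ and $\iota_\theta\hat b_1$. Use the value $0$ for a loop that is not contained in $O$. Each coordinate is locally constant on an open set and zero elsewhere, hence measurable. In this proof, ``almost'' means off a set of measure $C\delta$.

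Write $A_0=\mathrm{id}+\sum_kv_kv_k^T$ and $A'=\sum_uA'_uu$, a finite sum. The families (A), together with \eqref{equiv} and \eqref{relations}, show that the following equations almost hold:
\begin{align}
A_0\mathbf y(\theta)-\sum_kv_kv_k^T\mathbf y(\gamma_k\theta)&=0,\label{eqy}\\
A_0\mathbf x(\theta)-\sum_kv_kv_k^T\mathbf x(\gamma_k^{-1}\theta)+\sum_uA'_u\mathbf y(u^{-1}\theta)&=(\mathbf b(\theta),0,\dots,0).\label{eqx}
\end{align}
By Lemma \ref{code} and \eqref{eqy}, $\mathbf y$ is almost constant. So is the last sum in \eqref{eqx}, since it involves finitely many fixed diffeomorphisms. Applying Lemma \ref{code} to the last $r-1$ rows of \eqref{eqx} shows that $\mathbf x$ is almost constant. The first row then shows that $\mathbf b$ is almost constant.

By (B), $\mathbf b$ almost vanishes on $J_0$. For small $\delta$ its constant value must therefore be zero. Finally, (C) shows that
$$[m_t]=\pm\mathbf b(h(t)),\qquad [l_t]=\pm\big(\mathbf y_1(h(t))-\mathbf y_1(-h(t))\big)$$
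almost hold on $I_0$, and both right sides are almost zero.
\end{proof}

\begin{prop}\label{carry}
The test systems of Section 1 carry $H_2(M)$ in Example 1, carry $H_p(M)$ and $H_q(M)$ in Example 2, and carry $H_1(M)$ in Example 3.
\end{prop}

\begin{proof}
Let $O\subset M$ be open, with small defect $\delta$.

In Example 1, Proposition \ref{plug} provides $t\in I_0$ such that every $T_{a,t}$ lies in $O$, and the curves $m_t,l_t$ of every plug $G_b$ bound in $O\cap G_b$. Cap off the $T_{a,t}$ with these bounding chains. We obtain cycles in $O$. By \eqref{onto} and excision they generate $H_2(M,\bigcup G_b)$, which equals $H_2(M)$ because the plugs are disjoint balls.

In Example 2, let $O'$ be the set of $v\in\mathcal B$ with $S^{p-2}\times\{x'\}\times\{v\}\subset O$. It is open, and its defect for the $T_t$ and the two plugs is at most $C\delta$. So for some $t$ the circle $\partial D^2\times\{t\}$ bounds a chain $T'$ in $O'$, while $(S^p\setminus\inte X_p)\times\{(x',t)\}$ lies in $O$. Adding $S^{p-2}\times\{x'\}\times T'$ to the latter chain gives a cycle in $O$. Since $\mathcal B$ is a ball, replacing $T'$ by the standard disc does not change the class of this cycle in $M$. That class is therefore $[S^p\times pt]$. The other factor is treated in the same way.

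In Example 3, suppose that for one of the tubular neighborhoods, $O\cap(K'\times\RP^1)$ contains no loop homologous to the core. Then the double cover is trivial over this open set. So its preimage carries a locally constant $\Z_2$--valued function that takes different values on the two sheets. Restrict the function to the fibre over the base point, and extend it by zero to $f\colon\T\to\Z_2$. Off a set $E$ of measure $C\delta$ we have
$$f(\theta+\tfrac12)\ne f(\theta),\qquad f(\gamma_k\theta)=f(\theta)\quad\text{for all }k.$$
The second relation gives \eqref{split}, with $\frac12$ on the right. So $f$ is constant off a set of measure $C\delta$. For small $\delta$ this contradicts the first relation.
\end{proof}

We now pass from test systems to area. Fix a metric $g_0$ on $M$. On the foliated set $U$, let $\eta$ be the unit conormal to the leaves, which is defined up to sign. Let $U_0$ be an open neighborhood of the test families with compact closure in $U$. For a cycle $Z$, write $|\eta|_Z$ for the norm of the restriction of $\eta$ to its tangent planes.

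\begin{prop}\label{tilt}
Suppose that $k\ge2$ and that a test system carries $H_{n-k}(M)$. Then every $k$--cycle $Z$ that is nonzero in $H_k(M)$ satisfies
\begin{equation}\label{tiltbound}
\int_{Z\cap U_0}|\eta|_Z\,dA_{g_0}\ge c.
\end{equation}
\end{prop}

\begin{proof}
Choose vector fields $Y_1,\dots,Y_d$, tangent to the leaves and supported in $U_0$, that span the tangent space of the leaf at every point of the test families. For $\xi$ in a small ball of $\R^d$, let $\Phi_\xi$ be the composite of the time one flows of the $\xi_iY_i$. Choose $\xi$ uniformly at random.

After subdividing, we may assume that each family $\sigma_t$ and all its images $\Phi_\xi\sigma_t$ lie in one foliated chart, relatively compact in $U_0$. Call the transverse coordinate $\tau$. Then $\Phi_\xi\sigma_t$ lies in a plaque $\tau=\tau(t)$, and $\tau'(t)\ne0$.

For $p\in\sigma_t$, the map $\xi\mapsto\Phi_\xi(p)$ is a submersion into this plaque, uniformly in $p$ and $t$. So $\Phi_\xi(p)$ falls in a given ball of radius $\rho$ with probability at most $C\rho^{n-1}$. The simplex $\sigma_t$ is covered by $C\rho^{-(n-k)}$ balls of radius $\rho$. Hence $\Phi_\xi\sigma_t$ meets a given ball of radius $\rho$ with probability at most $C\rho^{k-1}$. Covering the slice of $Z$ by small balls, we get
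$$\mathrm{Prob}\big(\Phi_\xi\sigma_t\cap Z\ne\emptyset\big)\le C\,\mathcal H^{k-1}\big(Z\cap\{\tau=\tau(t)\}\big),$$
where $\mathcal H^{k-1}$ is Hausdorff measure.

Integrate in $t$, sum over the families, and use the coarea formula. The expected defect of $O=M\setminus\Phi_\xi^{-1}(Z)$ is at most $C$ times the integral in \eqref{tiltbound}. If that integral is small, then for some $\xi$ every class in $H_{n-k}(M)$ has a representative disjoint from $\Phi_\xi^{-1}(Z)$. This cycle is homologous to $Z$, so $[Z]=0$ by Poincar\'e duality.
\end{proof}

Fix a smooth function $\chi\colon M\to[0,1]$ that equals $1$ on $U_0$ and has compact support in $U$.

\begin{thm}\label{free}
Let $M$ be a closed $4$--manifold with $H_2(M)\neq0$ and $p=q=2$, or let $M=S^p\times S^q$ with $p,q\ge2$. Then $M$ is $\Z_2$--systolically free in dimensions $(p,q)$. Moreover, $\CP^2$ has metrics of arbitrarily small volume in which every closed surface of area at most $1$, orientable or not, is null-homotopic.
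\end{thm}

\begin{proof}
For $\ell\ge1$ consider the metric $g_0+\ell^2\chi^2\eta^2$. On any submanifold $Z$ it multiplies the area element by $(1+\ell^2\chi^2|\eta|_Z^2)^{1/2}$. Its volume is therefore at most $C\ell$. By Propositions \ref{carry} and \ref{tilt}, both systoles are at least $c\ell$. Hence
$$\frac{\vol(M)}{\sys_p(M)\cdot\sys_q(M)}\le\frac C\ell\longrightarrow0.$$

For $\CP^2$, use a single projective line in Example 1. Then \eqref{onto} holds over $\Z$, and we may choose the chain $T_a$ to be integral. Propositions \ref{carry} and \ref{tilt} now hold over $\Q$ as well, with the same proofs. So every integral cycle that is nonzero in $H_2(\CP^2;\Z)$ also has area at least $c\ell$.

A map of a closed connected surface into $\CP^2$ is null-homotopic exactly when it pulls back the generator of $H^2(\CP^2;\Z)$ to zero. This is detected by the integral fundamental class if the surface is orientable, and by the $\Z_2$ fundamental class if it is not. Rescale so that the lower bound on area becomes $2$. The volume is then at most $C/\ell$.
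\end{proof}

\section{Curvature Normalization}

The metrics just used have large curvature where $\chi$ is cut off. A conformal factor repairs this without changing the order of the volume. In any of the three examples, put $\epsilon=\ell^{-1/n}$ and
\begin{equation}\label{metric}
g_\ell=(\chi+\epsilon)^{-2}\big(g_0+\ell^2\chi^{2n}\eta^2\big).
\end{equation}

\begin{prop}\label{bounded}
The volume element of $g_\ell$ lies between $2^{-n}\ell$ and $2\ell$ times that of $g_0$. Each point is the center of a coordinate ball of fixed radius in which $g_\ell$ is uniformly positive definite and has uniformly bounded derivatives of each order. A fixed constant multiple of $g_\ell$ therefore has bounded geometry. Under the hypothesis of Proposition \ref{tilt}, $\sys_k(g_\ell)\ge c\ell$.
\end{prop}

\begin{proof}
The ratio of the volume elements is $\ell(\chi+\epsilon)^{-n}(\epsilon^{2n}+\chi^{2n})^{1/2}$, which gives the first claim. On $U_0$ we have $g_\ell\ge\frac14(g_0+\ell^2\eta^2)$, which with \eqref{tiltbound} gives the last.

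Away from the support of $\chi$ the metric is $\epsilon^{-2}g_0$, and there is nothing to prove. Cover a compact neighborhood of the support by finitely many foliated charts $(x,\tau)$, in which $\eta=\pm\omega\,d\tau$ with $\omega>0$. Center such a chart at a point $p$. Put $a=\chi(p)+\epsilon$ and $\Lambda=\ell a^n\ge1$, and substitute $x=a\bar x$, $\tau=a\bar\tau/\Lambda$. Then
$$g_\ell=\Big(\frac a{\chi+\epsilon}\Big)^2\Big(a^{-2}g_0+(\chi/a)^{2n}\omega^2\,d\bar\tau^2\Big).$$
In the new coordinates, $a^{-2}g_0$ is comparable to $|d\bar x|^2+\Lambda^{-2}d\bar\tau^2$. Its coefficients, and the functions $\omega$ and $\chi/a$, have uniformly bounded derivatives of each order. On a ball of fixed radius $\chi/a$ varies by at most $\frac14$, so $(\chi+\epsilon)/a$ lies in $[\frac34,\frac54]$.

If $\chi(p)\ge\epsilon$, then $\chi/a\ge\frac14$ on this ball. If $\chi(p)<\epsilon$, then $\Lambda\le2^n$. In either case the metric is uniformly positive definite.
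\end{proof}

In Example 3 we must still lengthen the nontrivial loops. This costs little, because few points lie on short ones. Let $\Omega(R)$ be the set of points lying on a loop of $g_\ell$--length at most $R$ that is nonzero in $H_1(M)$.

\begin{prop}\label{loops}
In Example 3, let $R=c_1\log\ell$, where $c_1>0$ is a sufficiently small constant. For large $\ell$, the $g_\ell$--volume of $\Omega(R)$ is at most $C\ell^{7/8}$.
\end{prop}

\begin{proof}
Let $\sigma$ be such a loop. Its $g_0$--length lies between $c$ and $2R$, and $\chi+\epsilon\ge c/R$ at some point of it. By \eqref{metric}, the function $\log(\chi+\epsilon)$ is uniformly Lipschitz for $g_\ell$. So $\chi+\epsilon\ge ce^{-CR}/R$ all along $\sigma$. For small $c_1$ and large $\ell$ this gives $\chi\ge\ell^{-1/(4n)}$. Thus $\sigma$ lies in one of the sets $K'\times\RP^1$, over a fixed compact subset of $K'$. Along $\sigma$ we have $g_\ell\ge\frac14\ell^{3/2}\eta^2$, whence
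\begin{equation}\label{drift}
\int_\sigma|\eta|\le\ell^{-1/2}.
\end{equation}

Cover that compact subset by finitely many flat trivializations, whose transition maps form a finite subset of $\Gamma$. The loop $\sigma$ can be cut into at most $CR$ arcs, each lying in one trivialization. The composite of the transitions around $\sigma$ is an element $\gamma\in\Gamma$, for which there are at most $e^{CR}$ possibilities. Its entries are at most $e^{CR}$ in size, and have a common denominator at most $e^{CR}$.

Lift $\sigma$ to $K'\times\T$, starting from a point with flat fibre coordinate $\theta$. Since $\sigma$ is nontrivial, the lift ends at $\theta+\frac12$. By \eqref{drift},
\begin{equation}\label{near}
\mathrm{dist}(\gamma\theta,\theta+\tfrac12)\le e^{CR}\ell^{-1/2}.
\end{equation}
In particular $\gamma\ne\mathrm{id}$. Also $\gamma\ne-\mathrm{id}$, because $\gamma$ is congruent to the identity modulo $3$. So the quadratic form $v\mapsto\det(v,\gamma v)$ is nonzero, and one of its coefficients has size at least $e^{-CR}$. By \eqref{near}, its value at the unit vector in direction $\theta$ has size at most $e^{CR}\ell^{-1/2}$.

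On the unit circle a quadratic form is a constant plus a sinusoid. So if one of its coefficients has size at least $\kappa$, it is at most $s$ in size on a set of measure at most $C(s/\kappa)^{1/2}$. For each $\gamma$, then, \eqref{near} confines $\theta$ to a set of measure $e^{CR}\ell^{-1/4}$. The union over $\gamma$ has measure at most $\ell^{-1/8}$ if $c_1$ is small. The starting point on $\sigma$ was arbitrary, so $\Omega(R)$ has $g_0$--volume at most $C\ell^{-1/8}$. Now use Proposition \ref{bounded}.
\end{proof}

\begin{thm}\label{main}
Each of the following manifolds has metrics of bounded geometry and arbitrarily large volume $V$ that satisfy the stated bounds, with $c=c(M)>0$.
\begin{enumerate}
\item[(a)] A closed orientable $n$--manifold with $n\ge3$ and $H_1(M;\Z_2)\ne0$: \ $\sys_{n-1}\ge cV$ and $\sys_1\ge c\log V$.
\item[(b)] A closed $4$--manifold with $H_2(M;\Z_2)\ne0$: \ $\sys_2\ge cV$.
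\item[(c)] $S^p\times S^q$ with $p,q\ge2$: \ $\sys_p\ge cV$ and $\sys_q\ge cV$.
\end{enumerate}
\end{thm}

\begin{proof}
Parts (b) and (c) follow from Propositions \ref{carry} and \ref{bounded}. These also give the bound on $\sys_{n-1}$ in (a), for the metric $g_\ell$.

Take $R$ as in Proposition \ref{loops}. If $\Omega(R/3)$ is empty, (a) is proved. Otherwise consider the $1$--Lipschitz function
$$\psi_0=\max\big(0,\ \log R-\mathrm{dist}_{g_\ell}(\,\cdot\,,\Omega(R/3))\big).$$
Smooth it in the uniform charts of Proposition \ref{bounded}. This gives $\psi\ge0$ with $|\psi-\psi_0|\le1$ and with uniformly bounded derivatives of each positive order, supported within distance $1+\log R$ of $\Omega(R/3)$. For large $\ell$ the support lies in $\Omega(R)$, as one sees by adding a tail to a loop.

The metric $g'=e^{2\psi}g_\ell$ again has uniform charts, obtained by dilating the old ones. Since $g'\ge g_\ell$, it has $\sys_{n-1}\ge c\ell$ and volume at least $c\ell$. Its volume is at most $C\ell+CR^n\ell^{7/8}\le C\ell$.

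A nontrivial $1$--cycle contains a nontrivial loop. If the $g_\ell$--length of this loop exceeds $R/3$, so does its $g'$--length. If not, the loop lies in $\Omega(R/3)$, where $e^\psi\ge R/e$. Its $g_\ell$--length is at least $c$, so its $g'$--length is at least $cR$. Hence $\sys_1(g')\ge c\log\ell$. Multiplying $g'$ by a fixed constant completes the proof.
\end{proof}

These rates cannot be improved. The logarithmic bound below sharpens that of \cite{ABG}. Its proof is the region growing argument of Leighton and Rao \cite{LR}.

\begin{prop}\label{upper}
Let $M^n$ have bounded geometry and volume $V$. If $H_k(M)\ne0$, then $\sys_k\le C_nV$. If $H_1(M)\ne0$, then $\sys_1\cdot\sys_{n-1}\le C_nV\log(2+V)$.
\end{prop}

\begin{proof}
We use the standard fact that $M$ has a triangulation with at most $C_nV$ simplices, each $C_n$--bilipschitz to a unit regular simplex. See \cite[Section 1]{ABG} and the references there. A simplicial $\Z_2$--cycle uses each simplex at most once, which proves the first claim.

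For the second, consider the dual graph, and let $\mathcal N\le C_nV$ be the number of its vertices plus the number of its edges. Let $L$ be the least length of a closed path in it that is nonzero in $H_1(M)$, so that $\sys_1\le C_nL$. Let $\rho_0$ be the largest integer with $2\rho_0+1<L$. If $\rho_0\le\log\mathcal N$, the first claim suffices. Assume otherwise.

Choose a vertex, and let $e(\rho)$ be one plus the number of edges with both ends within distance $\rho$ of it. Since $1\le e\le\mathcal N$, some $\rho<\rho_0$ has $e(\rho+1)\le\mathcal N^{1/\rho_0}e(\rho)$. At most $2e(\rho)(\log\mathcal N)/\rho_0$ edges leave the ball of that radius. Delete the ball and repeat in the remaining graph. The vertices are partitioned into balls, with at most $C\mathcal N(\log\mathcal N)/L$ edges between different balls.

The cycles in each ball are generated by closed paths of length at most $2\rho_0+1$, so they vanish in $H_1(M)$. A nonzero class in $H^1(M)$ is thus represented by a cocycle of the dual complex supported on the edges between balls. The $(n-1)$--simplices dual to its support form a nontrivial cycle. Hence $\sys_{n-1}\le C_n\mathcal N(\log\mathcal N)/L$.
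\end{proof}

Triangulating the metrics of Theorem \ref{main}(b) gives bounded degree triangulations of $\CP^2$ whose $2$--dimensional homological quantum codes have distance proportional to their length. Codes of linear distance are already known \cite{PK2}. The point here is that a single $4$--manifold supports them.

Two cases are not covered. Theorem \ref{main}(a) assumes orientability. More seriously, for $n\ge5$ and $2\le p\le n-2$ we have treated only products of two spheres. The plug removes the cost of isolated intersections between test cycles. In a manifold such as $\CP^3$, cycles of codimension two intersect in positive dimension and have triple points, and we do not know whether a foliation with the property \eqref{tiltbound} exists there.

\begin{thebibliography}{BISG}
\small

\bibitem[ABG]{ABG} H. Alpert, A. Balitskiy, L. Guth, \emph{Systolic almost-rigidity modulo 2}, arXiv:2206.01968.

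\bibitem[BY]{BY} J. Bourgain, A. Yehudayoff, \emph{Expansion in $SL_2(\R)$ and monotone expanders}, Geom. Funct. Anal. 23 (2013).

\bibitem[BISG]{BISG} R. Boutonnet, A. Ioana, A. Salehi Golsefidy, \emph{Local spectral gap in simple Lie groups and applications}, Invent. Math. 208 (2017); arXiv:1503.06473.

\bibitem[Ch]{Ch} L. Chen, \emph{$\Z_2$-coefficient homology $(1,2)$-systolic freedom of $\RP^3\#\RP^3$}, arXiv:1402.4504.

\bibitem[EKZ]{EKZ} S. Evra, T. Kaufman, G. Z\'emor, \emph{Decodable quantum LDPC codes beyond the square root distance barrier using high dimensional expanders}, Proc. FOCS (2020).

\bibitem[FL]{FL} M. Fr\k{a}czyk, B. Lowe, \emph{Minimal submanifolds and waists of locally symmetric spaces}, arXiv:2609.40200.

\bibitem[Fr]{Fr} M. H. Freedman, \emph{$Z_2$--systolic-freedom}, Geom. Topol. Monogr. 2 (1999), 113--123.

\bibitem[FH]{FH} M. H. Freedman, M. B. Hastings, \emph{Building manifolds from quantum codes}, Geom. Funct. Anal. 31 (2021); arXiv:2012.02249.

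\bibitem[FML]{FML} M. H. Freedman, D. A. Meyer, F. Luo, \emph{$Z_2$-systolic freedom and quantum codes}, in Mathematics of Quantum Computation, Chapman \& Hall/CRC (2002).

\bibitem[G]{G} M. Gromov, \emph{Systoles and intersystolic inequalities}, S\'emin. Congr. 1, Soc. Math. France (1996).

\bibitem[HHO]{HHO} M. B. Hastings, J. Haah, R. O'Donnell, \emph{Fiber bundle codes: breaking the $N^{1/2}\operatorname{polylog}(N)$ barrier for quantum LDPC codes}, Proc. STOC (2021).

\bibitem[I]{I} A. Ioana, \emph{Strong ergodicity, property (T), and orbit equivalence rigidity for translation actions}, J. Reine Angew. Math. 733 (2017).

\bibitem[KS]{KS} M. G. Katz, A. I. Suciu, \emph{Systolic freedom of loop space}, Geom. Funct. Anal. 11 (2001), 60--73; updated version, arXiv:math/0106153.

\bibitem[LR]{LR} T. Leighton, S. Rao, \emph{Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms}, J. ACM 46 (1999).

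\bibitem[Le]{Le} J. Levine, \emph{A characterization of knot polynomials}, Topology 4 (1965).

\bibitem[PK1]{PK1} P. Panteleev, G. Kalachev, \emph{Quantum LDPC codes with almost linear minimum distance}, IEEE Trans. Inform. Theory 68 (2022), 213--229.

\bibitem[PK2]{PK2} P. Panteleev, G. Kalachev, \emph{Asymptotically good quantum and locally testable classical LDPC codes}, Proc. STOC (2022).

\bibitem[SS]{SS} M. Sipser, D. A. Spielman, \emph{Expander codes}, IEEE Trans. Inform. Theory 42 (1996).

\end{thebibliography}

\end{document}
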